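\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem \ref{thm:finite}}
\newtheorem*{thmB}{Theorem \ref{thm:infinite}}
\newtheorem*{thmC}{Theorem \ref{thm:depth}}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\eps}{\epsilon}

\title[The desert ends at six]{The desert ends at six: finiteness of subfactors
with index in the interval $(4,6)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that, apart from Temperley--Lieb--Jones, there are only finitely many
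standard invariants of irreducible subfactors with index in $(4,6)$. Among these,
only the two Fuss--Catalan invariants at index $3+\sqrt5$ have infinite depth. The
interval is optimal, since there are infinitely many standard invariants at index
$6$. Finiteness was previously known up to index $5\frac14$, by enumerating
principal graphs. We use instead an inequality which holds along every geodesic in
the principal graph, and which bounds the depth in terms of the supertransitivity.
We then bound the supertransitivity using Frobenius--Schur indicators, a spectral
gap, and the arithmetic of the index.
\end{abstract}

\maketitle

The standard invariants of irreducible subfactors are known up to index $5\frac14$.
Above index $4$, the Temperley--Lieb--Jones invariant, with principal graph
$A_\infty$, occurs at every index, and very little else does. The classification
was begun by Haagerup \cite{Haa} and carried to index $5$ by many authors; see
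\cite{JMS,IMPPS}. Morrison and Peters \cite{MP} described this region as a desert,
and conjectured that $(5,3+\sqrt5)$ contains just two further examples. Afzaly,
Morrison and Penneys \cite{AMP}, building on Liu's work at index $3+\sqrt5$
\cite{Liu}, proved this and reached $5\frac14$.

At index $6$ the desert certainly ends. The construction of Bisch and Haagerup
\cite{BH}, applied to quotients of $\bZ/2*\bZ/3$, gives infinitely many standard
invariants there. Between $5\frac14$ and $6$, the $1$-supertransitive subfactors
have been classified by Liu, Morrison and Penneys \cite{LMP}. For higher
supertransitivity there was no finiteness result, and it was not known whether new
infinite depth subfactors appear. This paper shows that the desert runs all the way
to $6$, and resumes afterwards. Our main results are the following.

\begin{thmA}
Apart from Temperley--Lieb--Jones, there are only finitely many standard invariants
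of irreducible subfactors with index in $(4,6)\cup(6,6\frac15]$. At index $6$,
there are only finitely many without an intermediate subfactor.
\end{thmA}

\begin{thmB}
Let an irreducible subfactor have infinite depth and index in $(4,6\frac15]$. Then
its standard invariant is Temperley--Lieb--Jones, or it is one of the two
Fuss--Catalan invariants at index $3+\sqrt5$, or the index is $6$ and there is an
intermediate subfactor.
\end{thmB}

\begin{thmC}
A subfactor with index in $(4,6\frac15]$ and finite supertransitivity $k\ge2$ has
depth less than $410k$.
\end{thmC}

In particular, for all but finitely many $d\in(4,6\frac15]$, every irreducible
subfactor of index $d$ has principal graph $A_\infty$. We do not produce the finite
list in Theorem \ref{thm:finite}. Our bound on the supertransitivity comes from a
compactness argument, and we have not computed it.

Several ingredients have precedents. The earlier general criterion for finite depth
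is principal graph stability \cite{Pop,BP}, which requires that the graphs stop
branching at some depth. Morrison \cite{Mor} obtained an obstruction to principal
graphs from the graph planar algebra embedding theorem \cite{JP}, and our
inequality is in that spirit. Our estimates at the branch point are relatives of
the triple point obstructions of Ocneanu \cite{Haa} and Jones \cite{Jon}.
Cyclotomicity of the index was used to bound supertransitivity in
\cite{AY,CMS,CG}, for families in which arms are attached to a fixed finite graph.
Here the graph beyond the branch point is arbitrary. Finally, we describe
cyclotomic integers by combining Loxton's theorem \cite{Lox} with equidistribution
of torsion points, as Bajpai, Das, Kedlaya and Mello do in \cite{BDKM}.

In \S\ref{sec:gpa} we attach weights to loops on the principal graph. In
\S\ref{sec:depth} we use these weights to prove Theorem \ref{thm:depth}. In
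\S\ref{sec:st} we bound the supertransitivity, and in \S\ref{sec:finite} we deduce
the other two theorems. Our arguments need no computer, and the arithmetic behind
the constant $410$ is written out in Appendix \ref{app}. Computer enumeration
enters only through the published classification of the $1$-supertransitive case.

\section{Graph planar algebras}\label{sec:gpa}

\subsection{Notation}
Throughout, $\cP$ is the planar algebra of an irreducible subfactor of index
$d=\delta^2>4$, and $\cP$ is not Temperley--Lieb--Jones. Write $\delta=q+q^{-1}$
with $q>1$, and $[k]=(q^k-q^{-k})/(q-q^{-1})$. Let $n\ge2$ be the least integer
with $\cP_{n,\pm}\neq TL_{n,\pm}$, so that the supertransitivity is $n-1$. Put
\[
\kappa=\frac{[n+1]}{[n]},\qquad \mu=\frac{[n-1]}{[n]},\qquad \eta=\frac1{[n]}.
\]
Then $\kappa+\mu=\delta$ and $\kappa\mu=1-\eta^2$.

Let $X$ be the generating bimodule. We write $X^a$ for an alternating product of
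$a$ copies of $X$ and $\bar X$, with the first factor determined by the context.
We view $T\in\cP_{m,\pm}$ both as an element of $\End(X^m)$ and as a vector in
$\Hom(1,X^{2m})$. Its legs are numbered $1,\dots,2m$ clockwise, with $1,\dots,m$
on top. The trace $\tr$ is unnormalized, so the Jones--Wenzl projection $f^{(a)}$
has trace $[a+1]$. The one-click rotation $\rho\colon\cP_{m,\pm}\to\cP_{m,\mp}$
moves leg $2m$ to position $1$. It is unitary.

Let $\Gamma$ be the principal graph. For a vertex $v$, let $\alpha(v)$ be the sum
of $\dim w/\dim v$ over the edges from $v$ to vertices $w$ of greater depth. Let
$\beta(v)$ be the same sum over the edges to vertices of smaller depth. Thus
\begin{equation}\label{eq:ab}
\alpha(v)+\beta(v)=\delta .
\end{equation}

\subsection{Weights on loops}
Identify the edges from $v$ to $w$ with an orthonormal basis of isometries
$w\to v\otimes X$. A path $\pi$ of length $a$ from $v$ to $w$ then gives an
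isometry $w\to v\otimes X^a$. For $x\in\cP_a$ let $\langle x\rangle_\pi$ be the
scalar $\pi^*(1_v\otimes x)\pi$. Here the shading of $x$ is $+$ if $v$ is even and
$-$ if $v$ is odd.

Call $\pi$ \emph{geodesic} if the depth increases at every step. In that case
$\Hom(w,v\otimes X^{a-2})=0$, so the Jones projections annihilate $\pi$, and
\begin{equation}\label{eq:geod}
(1_v\otimes f^{(a)})\pi=\pi .
\end{equation}

For $T\in\cP_m$ and a loop $\gamma$ of length $2m$ based at $v$, the morphism
$\gamma^*(1_v\otimes T)\in\End(v)$ is a scalar $T(\gamma)$. Up to normalization,
these scalars are the image of $T$ in the graph planar algebra. Define
\[
W_T(\gamma)=(\dim v)^2\,|T(\gamma)|^2 .
\]

\begin{lem}\label{lem:W}
\begin{enumerate}
\item $W_{\rho T}(e_{2m}e_1\cdots e_{2m-1})=W_T(e_1\cdots e_{2m})$ for every loop
$e_1\cdots e_{2m}$.
\item Let $\pi$ be a path of length $a\le m$ from $v$ to $w$, and let
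$E_a\colon\cP_m\to\cP_a$ close up the $m-a$ rightmost strands. Then
\[
\sum_{\gamma\text{ beginning with }\pi}W_T(\gamma)
=\dim v\,\dim w\,\langle E_a(TT^*)\rangle_\pi .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The number $\dim v\cdot T(\gamma)=\tr(\gamma^*(1_v\otimes T))$ is the value of a
wheel with hub $T$ and rim $\gamma$. By sphericality, this value does not depend on
the base point. This proves (1).

For (2), the sum of the $|T(\gamma)|^2$ is the scalar
$(1_v\otimes T)^*(\pi\pi^*\otimes1)(1_v\otimes T)$, with $T$ viewed as a vector.
Taking the trace over $v$ shows that $\dim v$ times this scalar is
$\tr(\pi^*(1_v\otimes E_a(TT^*))\pi)=\dim w\,\langle E_a(TT^*)\rangle_\pi$.
\end{proof}

If $a<n$ and $T$ is killed by all caps among the legs $1,\dots,a$, then
$E_a(TT^*)$ lies in $TL_a$ and is killed by the Jones projections. Hence
\begin{equation}\label{eq:window}
E_a(TT^*)=\frac{\tr(TT^*)}{[a+1]}\,f^{(a)} .
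\end{equation}

\subsection{The first branch point}\label{sec:branch}
Write $f=f^{(n)}$, in either shading. Put $\tau=\tr/[n+1]$, and give $\cP_{n,\pm}$
the inner product $\tau(T^*S)$. Let $H_\pm$ be the orthogonal complement of
$TL_{n,\pm}$. Since $\cP_{n-1}=TL_{n-1}$, this is the space of lowest weight
vectors, that is, of elements killed by all $2n$ caps. So $\rho H_\pm=H_\mp$. Let
$h=\dim H_\pm\ge1$. We have
\[
A_\pm:=f\cP_{n,\pm}f=\bC f\oplus H_\pm\cong\bigoplus_Y M_{m_Y}(\bC).
\]
Here $Y$ runs over the vertices at depth $n$ of the principal graph (for $+$) or
the dual principal graph (for $-$), and $m_Y$ is the number of edges from $Y$ to
the vertex at depth $n-1$. A minimal projection in the block $Y$ has $\tau$-value
$p_Y=\dim Y/[n+1]$. Define
\[
z_\pm=\sum_Y\frac{m_Y}{p_Y}\,1_Y\in A_\pm,\qquad
z^\circ_\pm=z_\pm-(h+1)f,\qquad V_\pm=\tau\big((z^\circ_\pm)^2\big).
\]
As $\tau(z_\pm)=\sum m_Y^2=h+1$, the element $z_\pm^\circ$ lies in $H_\pm$.
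Computing with matrix units shows that $\sum bb^*=z_\pm$ when $b$ runs over an
orthonormal basis of $A_\pm$.

We also need $f'=\rho^{-1}(f)$. In $f$, the coefficient of the identity diagram
rotated by one click, in either direction, is $\eta'=(-1)^{n-1}\eta$. This is a
standard consequence of Wenzl's recursion. Since $f$ kills every diagram but the
identity,
\begin{equation}\label{eq:ff}
ff'=\eta'f,\qquad f\rho(f)=\eta'f .
\end{equation}
Thus $f$ and $f'$ are unit vectors with inner product $\eta'$.

\section{The depth of subfactors with index in the range $(4,6\frac15]$}
\label{sec:depth}

This section proves the following.

\begin{thm}\label{thm:depth}
A subfactor with index in $(4,6\frac15]$ and finite supertransitivity $k\ge2$ has
depth less than $410k$.
\end{thm}

The starting point is that a loop of length $2n$ cannot contain a geodesic of
length $n+1$. This gives an inequality valid at every index. Put
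\[
a_\pm=h+\frac{V_\pm}4,\qquad
R=\kappa h+\frac{V_++V_-+2\eta\sqrt{V_+V_-}}{4\mu}.
\]

\begin{prop}\label{prop:ineq}
Let $\pi$ be a geodesic of length $n-1$ in $\Gamma$ from $v$ to $w$. Let $\eps=+$
if $v$ is even and $\eps=-$ if $v$ is odd. Then
\[
a_\eps\,\alpha(w)+a_{-\eps}\,\beta(v)\le R .
\]
\end{prop}

\begin{proof}
Let $T\in\cP_{n,\eps}$ be killed by all caps among the legs $1,\dots,n-1$, and
consider the loops of length $2n$ beginning with $\pi$. By Lemma \ref{lem:W},
\eqref{eq:window} and \eqref{eq:geod}, their total weight is
$\dim v\,\dim w\,\kappa\,\tau(TT^*)$.

Some of these loops continue from $w$ along an edge $e$ to a deeper vertex $w'$.
Others return to $v$ along an edge $e'$ from a shallower vertex $v'$. No loop does
both, since it would then have to get from $w'$ to $v'$ in $n-1$ steps. We compute
the weight of each kind by Lemma \ref{lem:W}, rotating once for the second kind.
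Dividing by $\dim v\,\dim w$ gives
\begin{equation}\label{eq:excl}
\sum_e\frac{\dim w'}{\dim w}\,\langle TT^*\rangle_{\pi e}
+\sum_{e'}\frac{\dim v'}{\dim v}\,\langle(\rho T)(\rho T)^*\rangle_{e'\pi}
\le\kappa\,\tau(TT^*).
\end{equation}
The paths $\pi e$ and $e'\pi$ are geodesic. So by \eqref{eq:geod} we may replace
$T$ by $fT$ in the first sum, and $\rho T$ by $f\rho T$ in the second.

We now choose a family of elements $T$ for which both expectations add up to
constants. Let $S_1,\dots,S_h$ be an orthonormal basis of $H_\eps$, and put
\[
c_j=-\tfrac12\tau(S_jz^\circ_\eps),\qquad
c'_j=-\tfrac12\tau(\rho(S_j)z^\circ_{-\eps}).
\]
Define $b_j,b_j'$ by $b_j+\eta'b'_j=c_j$ and $\eta'b_j+b'_j=c'_j$, and let
$T_j=S_j+b_jf+b'_jf'$. Each $T_j$ is killed by the caps among legs $1,\dots,n-1$.
By \eqref{eq:ff},
\[
fT_j=S_j+c_jf,\qquad f\rho T_j=\rho S_j+c'_jf,
\]
\[
\tau(T_jT_j^*)=1+\frac{|c_j|^2+|c'_j|^2-2\eta'\operatorname{Re}(c_j\bar c'_j)}{1-\eta^2}.
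\]
We have $\sum S_jS_j^*=z_\eps-f$, $\sum\bar c_jS_j=-z^\circ_\eps/2$ and
$\sum|c_j|^2=V_\eps/4$. Therefore
\[
\sum_j(fT_j)(fT_j)^*=(z_\eps-f)-z^\circ_\eps+\frac{V_\eps}4f=a_\eps f .
\]
The $\rho S_j$ form an orthonormal basis of $H_{-\eps}$, so likewise
$\sum_j(f\rho T_j)(f\rho T_j)^*=a_{-\eps}f$.

Sum \eqref{eq:excl} over $T_1,\dots,T_h$. The left side becomes
$a_\eps\alpha(w)+a_{-\eps}\beta(v)$. The right side is at most $R$, by
Cauchy--Schwarz and $1-\eta^2=\kappa\mu$.
\end{proof}

Averaging along a long geodesic will compare $R$ with $(a_++a_-)\delta/2$. Since
$\delta-\kappa=\mu$, the difference is
\begin{equation}\label{eq:slack}
s:=\frac{(a_++a_-)\delta}2-R=\mu\Big(h-\frac\Lambda4\Big),
\end{equation}
where
\[
\Lambda=\frac{(1-\delta\mu/2)(V_++V_-)+2\eta\sqrt{V_+V_-}}{\mu^2}.
\]
To see that $s$ is positive we must bound $V_+$ and $V_-$. Separate bounds are not
enough when $h\le2$, and we use the fact that the two cannot be large together. Put
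$K=\delta\kappa-1$.

\begin{lem}\label{lem:V}
\begin{enumerate}
\item Every $p_Y$ is at least $1/(K+1)$. Moreover $h\le K$ and
$V_\pm\le h(K-h)^2/(K-h+1)$.
\item If $n$ is odd, then $V_+=V_-$.
\item Suppose $h=1$, and let $r_\pm\ge1$ be the ratio of the two weights $p_Y$ in
$A_\pm$. Then $V_\pm=(r_\pm-1)^2/r_\pm$, $r_\pm\le K$, and
$\sqrt{r_+r_-}\le\kappa+\eta$.
\item Suppose $h=2$, and let $p_\pm$ be the largest of the three weights $p_Y$ in
$A_\pm$. Then
\[
\eta^2+(1-\eta^2)(p_++p_-)\le\kappa^2(1-p_+)(1-p_-).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\delta\dim Y\ge m_Y[n]$, that is, $m_Y/p_Y\le K+1$. Since
$\sum m_Yp_Y=1$ and $\sum m_Y^2=h+1$, it follows that $h\le K$ and that
$m_Yp_Y\le(K-h+m_Y^2)/(K+1)$. Thus the spectrum of $z_\pm$ lies in $[z_0,K+1]$,
where $z_0=(K+1)/(K-h+1)$. Expanding $\tau((K+1-z_\pm)(z_\pm-z_0))\ge0$ gives
\[
V_\pm\le(K-h)(h+1-z_0)=\frac{h(K-h)^2}{K-h+1}.
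\]

(2) For odd $n$, the map $\rho^n$ is a trace preserving anti-isomorphism from $A_+$
to $A_-$.

For (3) and (4), the algebras $A_\pm$ are commutative. Let $y_1,\dots,y_{h+1}$ be
the minimal projections of $A_+$, with weights $p_1\ge\dots\ge p_{h+1}$. Define
$y'_j$ and $p'_j$ in the same way for $A_-$. The space
$\bC f\oplus\bC f'\oplus H_+$ has two orthonormal bases. The first consists of a
unit vector in $\bC f\oplus\bC f'$ orthogonal to $f$, given the index $0$, and the
$y_i/\sqrt{p_i}$. The second consists of a unit vector in $\bC f\oplus\bC f'$
orthogonal to $f'$, given the index $0$, and the $\rho^{-1}(y'_j)/\sqrt{p'_j}$. Let
$U$ be the unitary matrix of inner products between them. For $i,j\ge1$,
\[
|U_{00}|^2=\eta^2,\qquad|U_{i0}|^2=(1-\eta^2)p_i,\qquad|U_{0j}|^2=(1-\eta^2)p'_j .
\]
We claim that
\begin{equation}\label{eq:UP}
|U_{ij}|^2\le\kappa^2p_ip'_j\qquad(i,j\ge1).
\end{equation}
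Bend the bottom left leg of $y_i$ upwards, and the bottom right leg of $y'_j$
upwards. This gives two morphisms $X^{n-1}\to X^{n+1}$. The left and right partial
traces of any $y\in A_\pm$ both equal $(\tr y/[n])f^{(n-1)}$. So after rescaling,
these morphisms are partial isometries $u,u'$ with source $f^{(n-1)}$, and
$u'^*u=U_{ij}f^{(n-1)}$. Also $uu^*\le1\otimes y_i$ and $u'u'^*\le y'_j\otimes1$.
Hence
\[
[n]\,|U_{ij}|^2=\tr(uu^*u'u'^*)\le\tr\big((1\otimes y_i)(y'_j\otimes1)\big)
=\frac{\tr y_i\,\tr y'_j}{[n]},
\]
which is \eqref{eq:UP}.

(3) Here $V_+=1/p_1+1/p_2-4=(r_+-1)^2/r_+$, and $r_+\le K$ by (1). The same holds
for the other shading. The projection $y_2$ is $p_2f$ plus a vector of norm
$\sqrt{p_1p_2}$ in the line $H_+$, and similarly for $y_2'$. So
\[
|U_{22}|\ge\sqrt{p_1p'_1}-\eta\sqrt{p_2p'_2}.
\]
Now apply \eqref{eq:UP} and divide by $\sqrt{p_2p_2'}$.

(4) In a $4\times4$ unitary matrix, the entries of the block
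$\{0,1\}\times\{0,1\}$ and those of the block $\{2,3\}\times\{2,3\}$ have the same
sum of squared moduli. The first sum is at least $\eta^2+(1-\eta^2)(p_1+p_1')$. By
\eqref{eq:UP}, the second is at most $\kappa^2(1-p_1)(1-p_1')$.
\end{proof}

Substituting numbers in Lemma \ref{lem:V} gives the next statement. The details are
in Appendix \ref{app}.

\begin{lem}\label{lem:num}
If $n\ge3$ and $4<d\le6\frac15$, then $\Lambda\le3.92h$ and $0<R<408s$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Here $k=n-1$. Put $L=410k-1$, and suppose that $\Gamma$ has a vertex at depth $L$.
Choose a geodesic $v_0,\dots,v_L$ from the root to this vertex, and let
$\eps_i=(-1)^i$. By Proposition \ref{prop:ineq},
\[
a_{\eps_i}\alpha(v_{i+k})+a_{-\eps_i}\beta(v_i)\le R\qquad(0\le i\le L-k).
\]
Add these $409k$ inequalities. For $k\le j\le L-k$, the coefficient of
$\alpha(v_j)$ is $a_{\eps_{j-k}}$ and that of $\beta(v_j)$ is $a_{-\eps_j}$. These
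are equal. If $k$ is odd this holds because $\eps_{j-k}=-\eps_j$, and if $k$ is
even it holds by Lemma \ref{lem:V}(2).

There are $408k$ such values of $j$, half of each parity. We use \eqref{eq:ab} for
them, and discard the remaining terms, which are nonnegative. By \eqref{eq:slack},
\[
408k\,(R+s)\le409k\,R .
\]
So $408s\le R$, contradicting Lemma \ref{lem:num}.
\end{proof}

\section{Supertransitivity}\label{sec:st}

We now remove the dependence on $k$.

\begin{thm}\label{thm:st}
The supertransitivity of finite depth irreducible subfactors with index in
$(4,6\frac15]$ is bounded.
\end{thm}

In this section $\cP$ has finite depth, so $d$ is a cyclotomic integer \cite{ENO}.
It is the largest eigenvalue of the positive semidefinite integer matrix $\Delta$
of tensoring with $X\otimes\bar X$ on the even vertices. Hence every Galois
conjugate of $d$ is an eigenvalue of $\Delta$ and lies in $[0,d]$.

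The proof compares three estimates. If $d$ lies in $\bQ(\zeta_c)$, where
$\zeta_c=e^{2\pi i/c}$, then $n$ is at most a constant times $c$. If $n$ is large,
the other conjugates of $d$ stay at distance of order at least $1/n$ from $d$. On
the other hand, arithmetic supplies a conjugate within distance of order
$c^{-4/3}$.

\subsection{Frobenius--Schur indicators}
We first record how Galois averaging acts on roots of unity.

\begin{lem}\label{lem:avg}
Let $Q$ divide $N$, and let $\theta^N=1$. Let $\operatorname{av}(\theta)$ be the
average of $\theta^b$ over those $b\in(\bZ/N)^\times$ with $b\equiv1\pmod Q$. Let
$t$ be the order of $\theta^Q$. Then $|\operatorname{av}(\theta)|\le1/\varphi(t)$,
and $\operatorname{av}(\theta)=0$ unless $t$ is coprime to $Q$.
\end{lem}

\begin{proof}
By the Chinese remainder theorem, the average is a product of averages over the
$p$-primary parts $\theta_p$ of $\theta$. If $p\mid Q$, the factor is $\theta_p$
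when $\theta_p^Q=1$, and $0$ otherwise. If $p\nmid Q$ and $\theta_p$ has order
$p^j$, the factor is $1$, $-1/(p-1)$ or $0$, according as $j=0$, $j=1$ or $j\ge2$.
\end{proof}

\begin{prop}\label{prop:FS}
If $n\ge3$, $d\le6\frac15$ and $d\in\bQ(\zeta_c)$, then $n-1\le480480\,c$.
\end{prop}

\begin{proof}
Let $\cC$ be the even part of $\cP$. It is a spherical fusion category containing
the simple object $Y=f^{(2)}$, of dimension $d-1$. The indicator $\nu_m$ of $Y$ is
the trace of the rotation on $\Hom(1,Y^{\otimes m})$. Ng and Schauenburg
\cite[Theorem 4.1 and Proposition 4.5]{NS} show that
\begin{equation}\label{eq:NS}
\nu_m=\sum_Zw_Z\,\theta_Z^m\quad(m\ge1),\qquad\sum_Zw_Z=d-1 .
\end{equation}
Here $Z$ runs over the simple objects of the Drinfeld center of $\cC$, the twist
$\theta_Z$ is a root of unity, and
$w_Z=\dim Z\cdot\dim\Hom_\cC(Y,Z)/\dim\cC\ge0$. The dimensions of the simple
objects of $\cC$ form the eigenvector of $\Delta$ for the simple eigenvalue $d$,
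normalized to be $1$ at the unit. So they lie in $\bQ(d)$, and hence so do the
$w_Z$.

For $m\le n-1$, the space $\Hom(1,Y^{\otimes m})$ has a basis indexed by the
Temperley--Lieb diagrams in which no arc joins the two strands of one copy of $Y$.
The rotation permutes this basis. Every diagram has an arc joining adjacent points,
so in a fixed diagram each copy of $Y$ must be joined to the next. Therefore
\[
\nu_1=0,\qquad\nu_m=1\quad(2\le m\le n-1).
\]

Put $Q=30030\,c$, which is divisible by every prime up to $13$. Choose a multiple
$N$ of $Q$ with $\theta_Z^N=1$ for all $Z$. The automorphisms of $\bQ(\zeta_N)$
over $\bQ(\zeta_Q)$ fix the $w_Z$ and the integers $\nu_1,\dots,\nu_{n-1}$.
Averaging \eqref{eq:NS} over them gives
$\nu_m=\sum_Zw_Z\operatorname{av}(\theta_Z^m)$ for $m\le n-1$.

Suppose $n-1>16Q$, and put $m_j=1+jQ$ for $1\le j\le16$. Then
\[
1=\frac1{16}\sum_j\nu_{m_j}-\nu_1=\sum_Zw_Z\,D(\theta_Z),\quad\text{where }
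D(\theta)=\frac1{16}\sum_j\operatorname{av}(\theta^{m_j})-\operatorname{av}(\theta).
\]
If $\theta^Q=1$ then $D(\theta)=0$. Otherwise let $t>1$ be the order of $\theta^Q$.
Lemma \ref{lem:avg} gives $|\operatorname{av}(\theta)|\le\frac1{16}$. It also gives
$|\operatorname{av}(\theta^{m_j})|\le\frac1{16}$, unless $t\mid m_j$. If $t$
divides both $m_j$ and $m_{j'}$, then $t$ is coprime to $Q$, so $t\ge17$ and
$t\mid j-j'$, which forces $j=j'$. Thus $|D(\theta)|\le\frac3{16}$ in all cases. It
follows that $1\le3(d-1)/16<1$, a contradiction.
\end{proof}

\subsection{The second eigenvalue}

\begin{prop}\label{prop:gap}
Consider a sequence of finite depth planar algebras with $n\to\infty$, whose
indices $d$ converge to a limit in $(4,7\frac15)$. For each of them let $d'<d$ be
an eigenvalue of $\Delta$. Then $n(d-d')$ does not tend to $0$.
\end{prop}

\begin{proof}
Suppose that it does. Far enough along the sequence we can write
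$\sqrt{d'}=r+r^{-1}$ with $r=qe^{-u}>1$ and $u>0$. Then $nu\to0$. Let $\chi$ be a
real eigenvector of the adjacency matrix of $\Gamma$, with eigenvalue $\sqrt{d'}$.
Its even and odd halves have the same norm, which we take to be $1$.

Choose $S\in H_+$ with $\tr(SS^*)=1$, and regard $W_S$ as a measure on loops. For
$j\in\bZ/2n$, let $g_j$ be the function sending a loop to $\chi(v_j)/\dim v_j$,
where $v_j$ is its $j$-th vertex. Let $0\le a\le n-1$. Rotate the base point to
$v_j$, and apply Lemma \ref{lem:W} and \eqref{eq:window}. This gives
\[
\int g_jg_{j+a}\,dW_S
=\frac1{[a+1]}\sum_{v,w}\chi(v)\chi(w)\dim\Hom(w,v\otimes f^{(a)}),
\]
where $v$ runs over the vertices with the parity of $j$. The multiplicities here
are the entries of the $a$-th Chebyshev polynomial in the adjacency matrix. So the
integral equals
\[
\phi_a=\frac{r^{a+1}-r^{-a-1}}{(r-r^{-1})[a+1]}=C\,(x^a-\omega_a),
\]
where
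\[
x=e^{-u},\qquad C=\frac{1-q^{-2}}{1-r^{-2}}>0,\qquad
\omega_a=x^a\,\frac{e^{2(a+1)u}-1}{q^{2a+2}-1}.
\]

Let $\theta=\pi\ell/n$ with $\ell\in\bZ$. Then
\begin{equation}\label{eq:psd}
0\le\frac1{2n}\int\Big|\sum_je^{ij\theta}g_j\Big|^2dW_S
=\phi_0+2\sum_{a=1}^{n-1}\phi_a\cos a\theta+(-1)^\ell\psi .
\end{equation}
The number $\psi$ collects the antipodal terms. We do not know it, but it is
independent of $\ell$. Summing a geometric series gives
\[
1+2\sum_{a=1}^{n-1}x^a\cos a\theta=\big(1-(-1)^\ell x^n\big)P(\theta)-(-1)^\ell x^n,
\qquad P(\theta)=\frac{1-x^2}{|1-xe^{i\theta}|^2}.
\]
Add two instances of \eqref{eq:psd}, one at an angle $\theta_1$ with $\ell$ even
and one at an angle $\theta_2$ with $\ell$ odd. The unknown $\psi$ cancels. Writing
$\Omega(\theta)=\omega_0+2\sum_{a=1}^{n-1}\omega_a\cos a\theta$, we obtain
\[
\Omega(\theta_1)+\Omega(\theta_2)\le(1-x^n)P(\theta_1)+(1+x^n)P(\theta_2).
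\]

Along the sequence, let $\theta_1$ tend to a fixed $\theta\in(0,\pi)$ and let
$\theta_2$ tend to $\pi$. Divide by $u$. On the right, the first term is $O(nu)$
and the second tends to $1$. On the left, $\omega_a/u$ tends to
$t_a=2(a+1)/(q^{2a+2}-1)$, where $q>1$ now denotes the limiting value. Since
$nu\to0$, the terms $\omega_a/u$ with $a<n$ are dominated by a fixed summable
sequence. So we may pass to the limit, and then let $\theta\to0$. The result is
\[
1\ge2t_0+4(t_2+t_4+\cdots)\ge\frac4{q^2-1}.
\]
Thus $q^2\ge5$, and the limiting index is at least $7\frac15$. This is a
contradiction.
\end{proof}

\subsection{Cyclotomic integers}
We use Loxton's theorem \cite{Lox} in the following form. For every $B$ there is an
$L$ such that any cyclotomic integer, all of whose conjugates have modulus at most
$B$, is a sum of at most $L$ roots of unity.

\begin{prop}\label{prop:cyc}
Let $d_1,d_2,\dots\le6\frac15$ be distinct cyclotomic integers, and suppose all
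conjugates of $d_k$ lie in $[0,d_k]$. After passing to a subsequence, the following
hold.
\begin{enumerate}
\item The $d_k$ converge to a limit which is at least as large as each of them.
\item There are integers $c_k\to\infty$ with $d_k\in\bQ(\zeta_{c_k})$, and
conjugates $d'_k\ne d_k$, such that $d_k-d'_k=O(c_k^{-4/3})$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the $d_k$ are values of one Laurent polynomial.}
By Loxton's theorem, we may assume that $d_k$ is the sum of the coordinates of a
torsion point $\lambda_k\in\bT^L$, with $L$ fixed. By a diagonal argument, we may
assume that for each $e\in\bZ^L$ the root of unity $\lambda_k^e$ either is
eventually constant or has order tending to infinity. The exponents of the first
kind form a saturated subgroup of $\bZ^L$, so they have a complement $\bZ^J$.

Splitting each coordinate accordingly, we get $d_k=F(\xi_k)$ for large $k$. Here
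$F$ is a fixed Laurent polynomial in $J$ variables, with coefficients in some
$\bZ[\zeta_c]$. The $\xi_k\in\bT^J$ are torsion points, and the order of $\xi_k^e$
tends to infinity for every nonzero $e\in\bZ^J$.

Fix an automorphism $\sigma$ of $\bQ(\zeta_c)$. By Lemma \ref{lem:avg} and Weyl's
criterion, the images of $\xi_k$ under the extensions of $\sigma$ become
equidistributed in $\bT^J$. The values of $F^\sigma$ at these points are conjugates
of $d_k$. Hence
\begin{equation}\label{eq:range}
F^\sigma(\bT^J)\subset[0,6\tfrac15]\qquad\text{for every }\sigma .
\end{equation}

\emph{Step 2: one variable suffices.}
As $F$ is real on $\bT^J$, its Newton polytope is symmetric about the origin.
Suppose that the polytope has dimension at least $2$. Choose an edge, and an
integral linear form $\ell$ which attains its maximum $m$ on the polytope exactly
along that edge. Then $m>0$. Let $G$ be the sum of the terms of $F$ on the edge,
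and let $b,b'$ be the coefficients at its two ends.

For $y\in\bT^J$, the function $t\mapsto F^\sigma(t^\ell y)$ on $\bT$ is a real
trigonometric polynomial of degree at most $m$, in which $t^m$ has coefficient
$G^\sigma(y)$. Its alternating average over the $2m$ points $te^{\pi ij/m}$ is
$2\operatorname{Re}(G^\sigma(y)t^m)$. By \eqref{eq:range} this has modulus at most
$3.1$. So $|G^\sigma|\le1.55$ on $\bT^J$.

Up to a monomial factor, $G^\sigma$ is a polynomial
$\sigma b+\dots+(\sigma b')w^l$ in a single character $w$, with $l\ge1$. Averaging
over the $l$-th roots of unity shows that its maximum modulus is at least
$|\sigma b|+|\sigma b'|$. Thus $|\sigma b|+|\sigma b'|<2$, and so
$|\sigma(bb')|<1$, for every $\sigma$. This is impossible for the nonzero algebraic
integer $bb'$.

The polytope therefore lies in a line, and it is not a point because the $d_k$ are
distinct. So $d_k=F_1(\theta_k)$, where $F_1$ is a nonconstant Laurent polynomial
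in one variable over $\bZ[\zeta_c]$, real on $\bT$, and $\theta_k$ is a root of
unity of order $N_k\to\infty$. Put $c_k=cN_k$.

\emph{Step 3: conjugates near the maximum.}
Let $d_\infty$ be the maximum of $F_1$ on $\bT$. Then $d_k\le d_\infty$. Take an
arc $I_k$ of length $2\pi N_k^{-2/3}$, centered at a point where the maximum is
attained. The derivative vanishes there, so $F_1\ge d_\infty-O(N_k^{-4/3})$ on
$I_k$.

The conjugates of $\theta_k$ over $\bQ(\zeta_c)$ are the $e^{2\pi ij/N_k}$ with $j$
coprime to $N_k$ and in a fixed class modulo $\gcd(c,N_k)$. By inclusion and
exclusion, the number of them in $I_k$ is at least
\[
\frac{N_k^{1/3}\,\varphi(N_k)}{c\,N_k}-2^{\#\{p\,:\,p\mid N_k\}} .
\]
This tends to infinity, because $N/\varphi(N)$ and $2^{\#\{p\,:\,p\mid N\}}$ grow
more slowly than any power of $N$. Since $F_1$ takes each value boundedly many
times, one of these points gives a conjugate $d'_k\ne d_k$. Then
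\[
d_\infty-O(N_k^{-4/3})\le d'_k<d_k\le d_\infty ,
\]
which proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:st}]
Suppose there is a sequence of such subfactors, with indices $d_k$ and with
$n_k\to\infty$. By Proposition \ref{prop:FS}, each index occurs only finitely
often, so we may take the $d_k$ to be distinct. Pass to the subsequence of
Proposition \ref{prop:cyc}. Its limit lies in $(4,6\frac15]$. Proposition
\ref{prop:FS} gives $n_k=O(c_k)$, and so
\[
n_k(d_k-d'_k)=O(c_k^{-1/3})\longrightarrow0 .
\]
This contradicts Proposition \ref{prop:gap}.
\end{proof}

\section{Finiteness}\label{sec:finite}

We can now prove the remaining two theorems.

\begin{thm}\label{thm:finite}
Apart from Temperley--Lieb--Jones, there are only finitely many standard invariants
of irreducible subfactors with index in $(4,6)\cup(6,6\frac15]$. At index $6$,
there are only finitely many without an intermediate subfactor.
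\end{thm}

\begin{thm}\label{thm:infinite}
Let an irreducible subfactor have infinite depth and index in $(4,6\frac15]$. Then
its standard invariant is Temperley--Lieb--Jones, or it is one of the two
Fuss--Catalan invariants at index $3+\sqrt5$, or the index is $6$ and there is an
intermediate subfactor.
\end{thm}

The case $n=2$ is already known.

\begin{fact}[\cite{JMS,IMPPS,MP,Liu,LMP}]\label{fact}
Leave aside the subfactors of index $6$ which have an intermediate subfactor. Then
there are finitely many irreducible standard invariants with supertransitivity
exactly $1$ and index in $(4,6\frac15]$. All of them have finite depth, except for
the Fuss--Catalan invariants $A_3*A_4$ and $A_4*A_3$ at index $3+\sqrt5$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
If the standard invariant is not Temperley--Lieb--Jones, then $n=2$ by Theorem
\ref{thm:depth}. Now apply Fact \ref{fact}.
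\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Fact \ref{fact}, it is enough to consider $n\ge3$. By Theorem \ref{thm:depth}
the depth is finite, so by Theorem \ref{thm:st} the number $n$ is bounded. By
Theorem \ref{thm:depth} again, the depth is bounded.

Together with the bound on the index, this bounds the number of simple bimodules
and their dimensions. So there are finitely many possible fusion rules. By Ocneanu
rigidity, each is realized by only finitely many multi-fusion categories
\cite{ENO}, and each of those has at most one unitary structure up to equivalence
\cite{Reu}. The unitary category and the simple object $X$ determine $\cP$.
\end{proof}

\appendix
\section{Numerical estimates}\label{app}

Here we prove Lemma \ref{lem:num}, so $n\ge3$ and $4<d\le6.2$. Write
\[
\Lambda=B_1(V_++V_-)+B_2\sqrt{V_+V_-},\qquad
B_1=\frac{1-\delta\mu/2}{\mu^2},\qquad B_2=\frac{2[n]}{[n-1]^2}.
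\]

The ratio $[j+1]/[j]$ increases with $d$ and decreases with $j$, and
$\delta\mu=1+[n-2]/[n]$. So $\kappa$, $K$, $1/\mu$ and $B_1$ increase with $d$ and
decrease with $n$. The quantities $\kappa+\eta$ and $B_2$ also decrease with $n$.
The first equals $\delta-1/(\delta+1)$ at $n=3$ and $\delta-1/\delta$ at $n=4$, and
both of these increase with $d$. At $n=4$ we have $B_2=2\delta(d-2)/(d-1)^2$, which
decreases for $d\ge4$. Evaluating at the endpoints gives
\begin{align*}
n\ge3:&\quad K\le4.008,\quad\kappa^2\le4.045,\quad\kappa+\eta\le2.21,\quad\mu\ge0.478;\\
n\ge4:&\quad K\le3.962,\quad(\kappa+\eta)^2\le4.362,\quad B_1\le1.541,\quad B_2\le0.889 .
\end{align*}
When $n=3$ we have $V_+=V_-$ and $2B_1+B_2=d-1$. So in that case
$\Lambda\le5.2V_+$.

\smallskip\noindent\emph{Case $h\ge3$.}
Lemma \ref{lem:V}(1) gives $V_\pm\le h\cdot1.008^2/2.008<0.51h$. Hence
$\Lambda\le2.66h$ if $n=3$, and $\Lambda\le2.03h$ if $n\ge4$.

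\smallskip\noindent\emph{Case $h=2$.}
Suppose $p_+$ and $p_-$ are both at least $0.505$. Then the left side of Lemma
\ref{lem:V}(4) is at least $1$, and the right side is at most
$4.045\cdot0.495^2<1$. This is impossible, so for one of the shadings all three
weights lie in $[0.199,0.505]$. By convexity, for that shading
\[
V=\sum_Y\frac1{p_Y}-9\le\frac1{0.199}+\frac1{0.296}+\frac1{0.505}-9<1.39 .
\]
If $n=3$, then $\Lambda\le7.23$. If $n\ge4$, the other shading has
$V\le2\cdot1.962^2/2.962<2.6$, and
\[
\Lambda\le1.541\cdot3.99+0.889\sqrt{1.39\cdot2.6}<7.84=3.92h .
\]

\smallskip\noindent\emph{Case $h=1$.}
If $n=3$, then $r_+=r_-\le2.21$. So $V_+\le0.663$ and $\Lambda\le3.45$.

Let $n\ge4$, and say $r_+\ge r_-$. We know that $r_+\le3.962$ and
$r_+r_-\le4.362$. Put
\[
C_1=\sqrt{r_+r_-}+\frac1{\sqrt{r_+r_-}},\qquad
C_2=\sqrt{\frac{r_+}{r_-}}+\sqrt{\frac{r_-}{r_+}} .
\]
Then $V_++V_-=C_1C_2-4$ and $\sqrt{V_+V_-}=C_1-C_2$, so
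\[
\Lambda\le1.541(C_1C_2-4)+0.889(C_1-C_2).
\]
The right side increases with each of $r_+$ and $r_-$, so we may assume
$r_+r_-=4.362$. With $C_1$ thus fixed, it increases with $C_2$, so we may assume
$r_+=3.962$. Then $C_1=2.567\ldots$ and $C_2=2.424\ldots$, and $\Lambda<3.6$.

\smallskip
In every case $\Lambda\le3.92h$, so $s\ge0.478\cdot0.02h=0.00956h$. By Lemma
\ref{lem:V}(1) we have $V_\pm\le h\cdot3.008^2/4.008<2.26h$, so $a_\pm<1.565h$.
Therefore
\[
0<R<\frac{(a_++a_-)\delta}2<1.565\cdot2.49\,h<3.9h<408s .\qquad\qed
\]

\end{document}
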